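# Multilinear Gaussian kernels have Gaussian maximizers: sharp Lebesgue and Schatten bounds for metaplectic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Metaplectic operators, metaplectic Wigner distributions and quantizations, Brascamp–Lieb forms with quadratic phases, and bosonic Gaussian channels are all multilinear forms with a complex Gaussian kernel. We consider every such form, with each argument measured in a Lebesgue or Schatten norm of exponent in $[1,2]$. We prove that Gaussians determine its norm, that the norm is multiplicative, and that it is finite exactly when a dimension condition on isotropic subspaces holds. The interval $[1,2]$ cannot be enlarged. Consequences include the sharp $L^p\to S^q$ bound for the Weyl transform for all $p\le 2\le q$ and a sharp Young inequality for twisted convolution.

## 1. Introduction

Giacchi [Gi] characterized the metaplectic operators that are bounded between Lebesgue spaces. He applied this to shift-invertible metaplectic Wigner distributions and their pseudodifferential operators. We study the general question behind these results: which multilinear forms built from metaplectic operators are bounded, and what are their norms?

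### Setting

We write $\langle u,F\rangle$ for the bilinear distributional pairing, and $(f,h)=\int\bar fh$. A *Gaussian function* is $ce^{-x^TAx/2}$, with $c\ne0$, $A$ complex symmetric and $\operatorname{Re}A>0$. A *Gaussian distribution* on $\mathbb R^n$ is given by
$$\langle u,F\rangle=c\int_W e^{-Q(x,x)/2}F(x)\,dx ,$$
where $c\neq0$, $W\subset\mathbb R^n$ is a subspace, and $Q$ is a complex symmetric bilinear form on $W$ with $\operatorname{Re}Q\ge0$. The kernel of every metaplectic operator is a Gaussian distribution [Hö].

A *slot* is a space $\mathcal S(\mathbb R^n)$ with a norm $\|\cdot\|_p$ of one of two types.

- **Lebesgue:** the norm of $L^p(\mathbb R^n)$.
- **Schatten:** $n=2d$, and $\|f\|_p$ is the Schatten $S^p$ norm of the operator on $L^2(\mathbb R^d)$ with kernel $f$. We identify operators with their kernels.

Take $m$ slots, with dimensions $n_j$, exponents $p_j$ and completions $X_j$. Let $u$ be a Gaussian distribution on $\mathbb R^n$, where $n=\sum n_j$. Put
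$$\Lambda(f_1,\dots,f_m)=\langle u,f_1\otimes\dots\otimes f_m\rangle,\qquad N(u)=\sup_{0\ne f_j\in\mathcal S}\frac{|\Lambda(f_1,\dots,f_m)|}{\prod_j\|f_j\|_{p_j}} .$$
Let $G(u)$ be the same supremum over Gaussian functions. Computing $G(u)$ is a finite-dimensional problem.

### Previous results

For Lebesgue slots, Lieb [L1] proved $N=G$ in two situations, extending work of Beckner [Be] and Brascamp and Lieb [BL].

- The kernel is complex and $m=2$. This concerns operators $L^p\to L^q$ in a range of exponents $p\le q$; see also [Ep, Ja].
- The number $m$ is arbitrary and the kernel is *real*. Here Bennett, Carbery, Christ and Tao [BCCT] characterized finiteness.

Lieb also found the sharp bounds for one complex trilinear form, the ambiguity function [L2]. The preprint [P4] studies that inequality for metaplectic Wigner distributions.

The method of [L1] needs multiplicativity of the norm. For $m\ge3$ this comes from positivity of the kernel, and it is false for general trilinear forms even on Hilbert spaces [WH].

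For Schatten slots, Qiu and Xiong [QX] recently found the sharp $L^p\to S^{p'}$ bound for the Weyl transform. Klein and Russo [KR] had treated even $p'$. Gaussian optimizers for phase-covariant channels are studied in [GHG, FL, DTG, P2], and a quantum Young inequality in [P3].

The closest work is [P1]. It treats linear Gaussian maps from a Hilbert space to a Schatten class, and proves that Gaussian stationarity implies global optimality. I know [P1]–[P4] only in part, and special cases of Theorem 1 overlap with them.

### Results

**Theorem 1.** *Let $u$ be any Gaussian distribution, let the slots be of either type, and let $1\le p_j\le2$ for all $j$.*

(a) *$N(u)=G(u)$.*

(b) *If $u$ is a Gaussian function and all $p_j>1$, there is a maximizer in $\prod X_j$. It is unique up to scalar factors, and it consists of Gaussian functions.*

(c) *If $u'$ has slots of the same types and exponents, and corresponding slots are merged, then $N(u\otimes u')=N(u)N(u')$.*

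Let $\rho(x,\xi)F(t)=e^{i\xi\cdot(t-x/2)}F(t-x)$. The phase-space symmetries of $u$ form the subspace
$$\Gamma=\{z:\langle u,\rho(z)F\rangle=\langle u,F\rangle\ \ \forall F\}=\{(x,\xi):x\in W,\ Q(x,y)=i\xi\cdot y\ \ \forall y\in W\}.$$
We single out two subspaces $V_j',V_j''$ of the phase space $\mathbb R^{2n_j}$ of slot $j$. In a Lebesgue slot both equal $L=\{0\}\times\mathbb R^{n_j}$. In a Schatten slot they are the phase spaces of the first and second variables of the kernel. Put
$$\nu_j(I)=\dim(I\cap V_j')+\dim(I\cap V_j'').$$

**Theorem 2.** *Let $1\le p_j\le2$. Then $N(u)<\infty$ if and only if, for all isotropic subspaces $I_j\subset\mathbb R^{2n_j}$,*
$$\dim\big(\Gamma\cap(I_1\oplus\dots\oplus I_m)\big)\le\sum_j\Big[\frac{\dim I_j}{p_j}-\Big(\frac1{p_j}-\frac12\Big)\nu_j(I_j)\Big].\tag{1}$$

For $Q=0$ and Lebesgue slots, horizontal and vertical $I_j$ give the conditions of [BCCT].

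**Theorem 3.** *If $1/p_1+1/p_2<1$, then $N(u)/G(u)$ is unbounded over Gaussian functions $u$, already for two Lebesgue slots of dimension $2$.*

The same holds for every $m\ge2$, by tensoring with fixed Gaussians in the other slots. So $[1,2]^m$ cannot be replaced by a larger box in Theorem 1. We do not settle the remaining region, where exactly one exponent exceeds $2$ and $1/p_i+1/p_j\ge1$ for all $i\ne j$.

To my knowledge, Theorem 1 for general complex kernels with $m\ge3$ is new even for Lebesgue slots. So are its Schatten version for general kernels and exponents, and Theorem 2. Section 7 gives applications.

The proof does not use tensor products. The best Gaussian tuple supplies a family of annihilation operators. We apply them to a true maximizer, use random combinations of the results as test directions in the second variation, and conclude that they annihilate it.

Second-order conditions are central in [Ep, Ja], and Schatten Hessians are used in [QX]. Proposition 7 is a multilinear version of the stationarity principle of [P1]. The determinant estimate in Section 5 is modelled on [BCCT].

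## 2. Standard facts

For (F1), (F2) and (F4), see [Fo, Chapters 1, 4, 5] and [Hö, §5]. Let $a_k=(x_k+\partial_k)/\sqrt2$. The Bargmann transform $\mathcal B$ turns $a_k^*$ into multiplication by $z_k$, and $a_k$ into $\partial_{z_k}$.

**(F1)** Gaussian distributions are exactly the tempered distributions with $\mathcal Bu=ce^{z^TUz/2}$, where $c\neq0$, $U$ is symmetric and $\|U\|\le1$. Gaussian functions correspond to $\|U\|<1$. If $u'$ is a Gaussian function with data $(c',U')$, then
$$|\langle u,u'\rangle|=|cc'|\,|\det(1-U'U)|^{-1/2}.$$
Metaplectic operators preserve both classes. Those lying over $K=\mathrm{Sp}\cap \mathrm O\cong \mathrm U(n)$ act, up to a phase, by unitary changes of $z$.

**(F2)** Up to a phase, every $L^2$-normalized Gaussian function is $\hat kg_s$, with $k\in K$ and $s\in[0,\infty)^n$, where
$$\mathcal Bg_s=\prod_a(\cosh s_a)^{-1/2}e^{\tanh(s_a)z_a^2/2}.$$

**(F3)** In each slot, any Gaussian function can be brought to a multiple of a *standard Gaussian* by a metaplectic operator that is a multiple of an isometry of the slot.

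In a Lebesgue slot the standard Gaussian is $e^{-|x|^2/(2p)}$; use a chirp and a linear change of variables. In a Schatten slot the standard Gaussians are
$$\bigotimes_{k=1}^d\lambda_k^{a_k^*a_k},\qquad 0\le\lambda_k<1,$$
with $0^0=1$. Here one uses $f\mapsto\hat S_1f\hat S_2$ with $\hat S_1,\hat S_2$ metaplectic. This is the Schmidt decomposition of a pure Gaussian state [BR].

**(F4)** The semigroup $T_\varepsilon=e^{-\varepsilon(|x|^2-\Delta)/2}$ replaces $U$ by $e^{-2\varepsilon}U$, and $T_\varepsilon u\to u$ in $\mathcal S'$ as $\varepsilon\to0$. It factors over the variables and is a contraction of every slot. In a Schatten slot it acts as $f\mapsto T_\varepsilon fT_\varepsilon$.

## 3. Analysis in one slot

Fix a slot $X$ with $1<p\le2$, and put $r=p-1$.

In a Schatten slot, write $f=\sum_ks_k\,e_k\otimes\overline{e_k'}$ with $s_k\ge0$. We complete $(e_k)$ and $(e'_k)$ to orthonormal bases, with $s_k=0$ for the added indices. If necessary we pad one family with zero vectors, so that the index sets agree. For an operator $h$ put
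$$h_{kl}=(e_k,he_l'),\qquad h^\pm_{kl}=\tfrac12\big(h_{kl}\pm\overline{h_{lk}}\big).$$

The duality map is $Jf=|f|^{p-2}f$ in a Lebesgue slot and $Jf=\sum s_k^r\,e_k\otimes\overline{e'_k}$ in a Schatten slot. If $\|f\|_p=1$, then $(Jf,\cdot)$ is the unique functional of norm one that equals $1$ at $f$. The inverse of $J$ is the analogous map for $p'$. By (F3), both maps preserve Gaussian functions.

### A scalar inequality

For real $(s,t)\ne(0,0)$ define, by continuity when $s=t$,
$$[s,t]=\frac{\operatorname{sgn}(s)|s|^r-\operatorname{sgn}(t)|t|^r}{s-t}.$$
This is symmetric, invariant under $(s,t)\mapsto(-s,-t)$, homogeneous of degree $r-1$, and comparable to $\max(|s|,|t|)^{r-1}$.

**Lemma 4.** *Let $0\le\lambda<1$ and $\sigma^\pm=[1,\pm\lambda]$. If $s\ge0$, $t\in\mathbb R$ and $(s,\lambda t)\ne(0,0)$, then*
$$[s,\lambda t]\ge\tfrac12\big(\sigma^-[s,t]+\sigma^+[s,-t]\big).$$

*Proof.* By homogeneity and continuity, assume $s=1$ and $\lambda t\ne1$. Put $F(t)=[1,t]$ and $R(t)=F(t)/F(-t)$. Then $R(1/t)=R(t)$, $R(-t)=1/R(t)$, and
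$$R(e^{-2v})=\frac{\tanh rv}{\tanh v}\qquad(v>0).$$
The logarithmic derivative in $v$ is $2r/\sinh(2rv)-2/\sinh(2v)$, which is nonnegative because $r\le1$. Hence $R$ is nonincreasing on $[-1,1]$.

Apply the identity $2(1-xy)=(1-x)(1+y)+(1+x)(1-y)$ to $x=\operatorname{sgn}(t)|t|^r$ and $y=\lambda^r$. After rearranging,
$$F(\lambda t)-\tfrac12\big(F(-\lambda)F(t)+F(\lambda)F(-t)\big)=\tfrac12F(-t)F(-\lambda)\,\frac{\lambda-t}{1-\lambda t}\,\big(R(t)-R(\lambda)\big).$$
For $|t|\le1$ the right side is nonnegative by monotonicity. For $|t|>1$ the fraction equals $(1-\lambda/t)/(\lambda-1/t)$ and $R(t)=R(1/t)$, so the right side is again nonnegative. ∎

### The second variation

Let $\|f\|_p=1$. In a Lebesgue slot, call $h\in X$ *admissible* if $h=0$ a.e. on $\{f=0\}$ and
$$H_f(h):=\int_{f\neq0}|f|^p\big(r(\operatorname{Re}h/f)^2+(\operatorname{Im}h/f)^2\big)<\infty .$$
In a Schatten slot, call $h\in X$ *admissible* if $h_{kl}=0$ whenever $s_k=s_l=0$, and
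$$H_f(h):=\sum_{s_k+s_l>0}\ \sum_\pm\,[s_l,\pm s_k]\,|h^\pm_{kl}|^2<\infty.$$
The admissible vectors form a complex vector space containing $f$, on which $H_f$ is a positive definite real quadratic form.

Call an admissible $h$ *simple* if $h/f$ is bounded (Lebesgue) or only finitely many $h_{kl}$ are nonzero (Schatten). Every admissible $h$ is the limit in $X$ of simple vectors $h^{(M)}$ with $H_f(h^{(M)})\le H_f(h)$. To see this, restrict $h$ to $\{|h|\le M|f|\}$, or to $k,l\le M$.

**Lemma 5.** *For simple $h$ and real $t\to0$,*
$$\|f+th\|_p^p=1+pt\operatorname{Re}(Jf,h)+\tfrac p2t^2H_f(h)+o(t^2).$$

*Proof.* In a Lebesgue slot this is Taylor's formula.

In a Schatten slot only a finite diagonal block of $f$ is perturbed. On that block put $\tilde h=\begin{pmatrix}0&h\\h^*&0\end{pmatrix}$, and define $\tilde f$ likewise. Then $\operatorname{tr}|f+th|^p=\frac12\operatorname{tr}|\tilde f+t\tilde h|^p$.

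The compression of $\tilde h$ to $\ker\tilde f$ vanishes. So the eigenvalues issuing from $0$ are $O(t^2)$ and contribute $O(|t|^{2p})=o(t^2)$. We may therefore replace $|x|^p$ by a smooth function $\varphi$ that vanishes near $0$ and equals $|x|^p$ near the nonzero eigenvalues.

The second derivative of $\operatorname{tr}\varphi(\tilde f+t\tilde h)$ at $0$ is the sum of the squared moduli of the entries of $\tilde h$, in an eigenbasis of $\tilde f$, weighted by the divided differences of $\varphi'$ [Bh, §V.3]. The eigenvalues are $\pm s_k$. The entries have modulus $|h^+_{kl}|$ for equal signs and $|h^-_{kl}|$ for opposite signs. This gives the formula. ∎

### Ladder operators

To a standard Gaussian $g$ we attach $n$ pairs of operators $D_\alpha,E_\alpha$, and positive numbers $\sigma_\alpha^\pm$. Each operator is a complex linear combination of the coordinates and the partial derivatives.

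In a Lebesgue slot, put
$$D_\alpha=\partial_\alpha+x_\alpha/p,\qquad E_\alpha^*=\partial_\alpha+x_\alpha/p',\qquad\sigma_\alpha^+=r,\qquad\sigma_\alpha^-=1.$$
In a Schatten slot, each mode $(a,\lambda)=(a_k,\lambda_k)$ contributes two indices, $b=a$ and $b=ia$. With $c=1-\lambda^p$, put $\sigma_b^\pm=[1,\pm\lambda]$ and
$$D_bf=\frac{bf+fb^*-\lambda(fb+b^*f)}{\sqrt{2c}},\qquad E_b^*f=\frac{bf+fb^*-\lambda^r(fb+b^*f)}{\sqrt{2c}}.$$
In both cases $E_\alpha$ is the formal $L^2$ adjoint of $E^*_\alpha$. The following properties hold.

- **(L1)** $[D_\alpha,E_\beta]=\delta_{\alpha\beta}$ and $[D_\alpha,D_\beta]=[E_\alpha,E_\beta]=0$, the brackets here being commutators.
- **(L2)** $D_\alpha g=0$ and $E_\alpha^*Jg=0$.
- **(L3)** $E_\alpha-\sigma_\alpha^+D_\alpha$ and $i(E_\alpha+\sigma_\alpha^-D_\alpha)$ are skew-symmetric on $L^2$.

In a Lebesgue slot these are immediate; the operators in (L3) are $-p\partial_\alpha$ and $ix_\alpha$.

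In a Schatten slot, (L1) follows from $aa^*-a^*a=1$, and (L2) from $a\lambda^{a^*a}=\lambda\,\lambda^{a^*a}a$. For (L3), use $1\pm\lambda\sigma^\pm=\sigma^\pm\pm\lambda^r$. It shows that the two operators are real multiples of
$$f\mapsto(b^*-b)f-f(b^*-b),\qquad f\mapsto i\big((b+b^*)f+f(b+b^*)\big).$$

For $w\in\mathbb C$, write $\omega_\alpha(w)=\sigma_\alpha^+(\operatorname{Re}w)^2+\sigma_\alpha^-(\operatorname{Im}w)^2$.

**Lemma 6 (energy inequality).** *Let $\|f\|_p=1$ and $Jf\in\mathcal S$. Then each $D_\alpha f$ is admissible. With $\mu_\alpha=(Jf,D_\alpha f)$ and $h_\alpha=D_\alpha f-\mu_\alpha f$,*
$$\sum_\alpha\operatorname{Re}(E_\alpha^*Jf,D_\alpha f)\ge\sum_\alpha\Big[\omega_\alpha(\mu_\alpha)+\tfrac12\sigma_\alpha^-H_f(h_\alpha)+\tfrac12\sigma_\alpha^+H_f(ih_\alpha)\Big].\tag{2}$$

*Proof.* Put $\psi=Jf$.

*Lebesgue slot.* Since $f=|\psi|^{p'-2}\psi$ and $p'\ge2$, the function $f$ is $C^1$, and $f$ and $\nabla f$ decrease rapidly. We have $\nabla f=0$ a.e. on $\{f=0\}$. Elsewhere,
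$$|f|^{p-2}|\nabla f|^2\le C|\psi|^{p'-2}|\nabla\psi|^2.$$
Thus $D_\alpha f$ is admissible.

If $D_\alpha f/f=v+iv'$ with $v,v'$ real, then $E_\alpha^*\psi/\psi=rv+iv'$. Also, $\mu_\alpha$ is the mean of $D_\alpha f/f$ for the probability density $|f|^p$. Hence
$$\operatorname{Re}(E^*_\alpha\psi,D_\alpha f)=\int|f|^p\,\omega_\alpha(D_\alpha f/f)=\omega_\alpha(\mu_\alpha)+H_f(h_\alpha).$$
Since $r\le1$, we have $H_f(h)\ge rH_f(ih)$. This gives (2).

*Schatten slot.* We prove (2) for each mode separately. Since $f=\psi|f|^{2-p}=|f^*|^{2-p}\psi$, the operators $af$, $a^*f$, $fa$ and $fa^*$ are trace class. The vectors $e_k,e_k'$ with $s_k>0$ are Schwartz functions. So for $s_k+s_l>0$ we can define
$$\beta^\pm_{kl}=\tfrac12\big((e_k,ae_l)\pm(e'_k,ae'_l)\big),\qquad y^\pm_{kl}=(s_l\mp\lambda s_k)\beta^\pm_{kl},$$
moving $a$ onto the Schwartz vector where necessary.

The operators $a\psi$, $a^*\psi$, $\psi a$ and $\psi a^*$ are Hilbert–Schmidt, and $s_k^p\le s_k^{2r}$. Therefore
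$$\sum_{k,l}(s_k^p+s_l^p)|\beta^\pm_{kl}|^2<\infty.\tag{3}$$
The entries of $D_bf$ with $s_k=s_l=0$ vanish. For the other entries, with $b=\tau a$ and $\tau\in\{1,i\}$, matrix multiplication gives
$$\sqrt{2c}\,(D_bf)^\pm_{kl}=\tau y^\pm_{kl}\pm\overline{\tau y^\pm_{lk}}.\tag{4}$$
By (3) and (4), $D_bf$ is admissible.

Formula (4) also holds for $E_b^*\psi$, with $y^\pm_{kl}$ replaced by
$$(s_l^r\mp\lambda^rs_k^r)\beta_{kl}^\pm=[s_l,\pm\lambda s_k]\,y_{kl}^\pm .$$
Terms with $s_l=\lambda s_k=0$ are read as zero. The cross terms cancel on summing over $\tau$, and we obtain
$$\sum_b|(D_bf)^\pm_{kl}|^2=\frac{|y^\pm_{kl}|^2+|y_{lk}^\pm|^2}{c},\tag{5}$$
$$\sum_b\operatorname{Re}(E_b^*\psi,D_bf)=\frac1c\sum_{k,l,\pm}\Big([s_l,\pm\lambda s_k]\,|y^\pm_{kl}|^2+[s_k,\pm\lambda s_l]\,|y^\pm_{lk}|^2\Big).\tag{6}$$

Put $\kappa^\pm_{kl}=\frac12\big(\sigma^-[s_l,\pm s_k]+\sigma^+[s_l,\mp s_k]\big)$, which is symmetric in $k,l$. Since $(ih)^\pm=ih^\mp$,
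$$\tfrac12\sigma^-H_f(h)+\tfrac12\sigma^+H_f(ih)=\sum_{k,l,\pm}\kappa_{kl}^\pm|h_{kl}^\pm|^2 .$$
Lemma 4 says that $[s_l,\pm\lambda s_k]\ge\kappa_{kl}^\pm$. Off the diagonal, $h_b$ and $D_bf$ have the same entries. So by (5), the terms of (6) with $k\ne l$ sum to at least
$$\sum_b\sum_{k\ne l,\,\pm}\kappa^\pm_{kl}|(h_b)^\pm_{kl}|^2.$$

On the diagonal, $[s_k,\pm\lambda s_k]=\sigma^\pm s_k^{p-2}$. Moreover, $\mu_b$ is the mean of $(D_bf)_{kk}/s_k$ for the probability weights $s_k^p$. So the diagonal terms of (6) sum to
$$\sum_b\sum_ks_k^p\,\omega_b\Big(\frac{(D_bf)_{kk}}{s_k}\Big)=\sum_b\Big(\omega_b(\mu_b)+\sum_{k,\pm}[s_k,\pm\lambda s_k]\,|(h_b)^\pm_{kk}|^2\Big).$$
Applying Lemma 4 to the last sum completes the proof. ∎

## 4. Proof of Theorem 1

First let $u$ be a Gaussian function and $1<p_j\le2$. Call a tuple of unit vectors $f=(f_j)$ *stationary* if $\Lambda(f)\ne0$ and
$$\Lambda(f_1,\dots,f_{j-1},h,f_{j+1},\dots,f_m)=\Lambda(f)\,(Jf_j,h)\quad\text{for all $j$ and $h$}.\tag{7}$$
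A normalized maximizer is stationary, by uniqueness of norming functionals. Since $u\in\mathcal S$, (7) implies $Jf_j\in\mathcal S$, and then (7) holds for all tempered distributions $h$.

**Proposition 7.** *Let $g$ be a stationary tuple of Gaussian functions, and let $f$ be a maximizer in $\prod X_j$. Then $f_j$ is a multiple of $g_j$ for every $j$.*

*Proof.* By (F3), we may assume that each $g_j$ is a multiple of a standard Gaussian. Normalize so that $\|f_j\|_{p_j}=1$ and $\Lambda(f)=N(u)=1$. The index $\alpha$ now runs over the $n$ ladder indices of all the slots, and $j(\alpha)$ is the slot of $\alpha$. Write $\mathbf g=\bigotimes g_j$ and $\mathbf f=\bigotimes f_j$.

**Step 1: a matrix $Z$.** By (L1), the $D_\alpha$ and $E_\alpha$ form a basis of the span of the coordinates and partial derivatives. Within this span, the operators $R$ with $\langle u,R\,\cdot\rangle=0$ form an $n$-dimensional subspace. It contains no nonzero combination of the $D_\beta$, because
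$$\langle u,D_\beta E_\alpha\mathbf g\rangle=\delta_{\alpha\beta}\Lambda(g).$$
Hence there is a matrix $Z$ such that
$$\langle u,E_\alpha F\rangle=\sum_\beta Z_{\alpha\beta}\langle u,D_\beta F\rangle\qquad(F\in\mathcal S').\tag{8}$$
Taking $F=E_\beta\mathbf g$ gives $Z_{\alpha\beta}=\langle u,E_\alpha E_\beta\mathbf g\rangle/\Lambda(g)$. So $Z$ is symmetric. By stationarity of $g$ and (L2),
$$Z_{\alpha\beta}=0\quad\text{if }j(\alpha)=j(\beta).\tag{9}$$

**Step 2: a strict bound on $Z$.** For $0\ne w\in\mathbb C^n$, put
$$v_\alpha=\sigma_\alpha^+\operatorname{Re}w_\alpha-i\sigma_\alpha^-\operatorname{Im}w_\alpha,\qquad R=\sum_\alpha(w_\alpha E_\alpha-v_\alpha D_\alpha).$$
By (L3), $R$ is skew-symmetric, so $e^{tR}=\rho(tz)$ for some real $z\ne0$. Gaussian integration gives $\langle u,\rho(tz)\mathbf g\rangle=\Lambda(g)e^{\gamma t^2/2}$ for some $\gamma\in\mathbb C$. This tends to $0$ as $t\to\infty$, so $\operatorname{Re}\gamma<0$. On the other hand,
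$$\gamma=\langle u,R^2\mathbf g\rangle/\Lambda(g)=w^TZw-\sum_\alpha v_\alpha w_\alpha,$$
and $\operatorname{Re}(v_\alpha w_\alpha)=\omega_\alpha(w_\alpha)$. By compactness of the unit sphere, there is $\theta>1$ with
$$\theta\operatorname{Re}w^TZw\le\sum_\alpha\omega_\alpha(w_\alpha)\qquad(w\in\mathbb C^n).\tag{10}$$

**Step 3: a random vector.** Let $\Sigma$ and $\Sigma'$ be the diagonal matrices with entries $\frac12(\sigma_\alpha^-+\sigma_\alpha^+)$ and $\frac12(\sigma_\alpha^--\sigma_\alpha^+)$. Then (10) reads
$$\operatorname{Re}w^T(\theta Z+\Sigma')w\le w^*\Sigma w.$$
Replacing $w$ by $iw$ shows that the real quadratic form
$$\tfrac12w^*\Sigma w+\tfrac12\operatorname{Re}w^T(\theta Z+\Sigma')w$$
is nonnegative. It therefore equals $\mathbb E(\operatorname{Re}w^T\zeta)^2$ for a centred Gaussian random vector $\zeta\in\mathbb C^n$. Equivalently,
$$\mathbb E\,\zeta\zeta^*=\Sigma,\qquad\mathbb E\,\zeta\zeta^T=\theta Z+\Sigma'.$$
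By (9), the variables $\operatorname{Re}\zeta_\alpha$ and $\operatorname{Im}\zeta_\alpha$ belonging to any one slot are mutually uncorrelated. Their variances are $\sigma_\alpha^-/2$ and $\sigma_\alpha^+/2$, respectively.

**Step 4: the second variation at $f$.** For $h,h'$ in two different slots, let $\Lambda''(h,h')$ be $\Lambda(f)$ with the corresponding two arguments replaced by $h$ and $h'$. Let $k_j\in X_j$ be simple for $f_j$, and put $c_j=(Jf_j,k_j)$. Expand the logarithms of both sides of
$$|\Lambda(f+tk)|\le\prod_j\|f_j+tk_j\|_{p_j},$$
using (7) and Lemma 5. The first-order terms agree. The second-order terms give
$$\operatorname{Re}\Big[\sum_{i\ne j}\Lambda''(k_i,k_j)-\Big(\sum_jc_j\Big)^2\Big]\le\sum_j\big[H_{f_j}(k_j)-p_j(\operatorname{Re}c_j)^2\big].$$
Approximating by simple vectors, we get, for all admissible $k_j$ with $(Jf_j,k_j)=0$,
$$\operatorname{Re}\sum_{i\ne j}\Lambda''(k_i,k_j)\le\sum_jH_{f_j}(k_j).\tag{11}$$

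**Step 5: conclusion.** Define $\mu_\alpha$ and $h_\alpha$ from $f_{j(\alpha)}$ as in Lemma 6. Let $\mathcal E$ and $\mathcal R$ be the left and right sides of (2), summed over all slots. Thus $\mathcal E\ge\mathcal R\ge0$.

Apply (8) with $F=D_\alpha\mathbf f$, and use (7) and (9):
$$\begin{aligned}
\mathcal E&=\operatorname{Re}\sum_\alpha\langle u,E_\alpha D_\alpha\mathbf f\rangle
=\operatorname{Re}\sum_{\alpha,\beta}Z_{\alpha\beta}\langle u,D_\beta D_\alpha\mathbf f\rangle\\
&=\operatorname{Re}\mu^TZ\mu+\operatorname{Re}\sum_{j(\alpha)\ne j(\beta)}Z_{\alpha\beta}\Lambda''(h_\alpha,h_\beta).
\end{aligned}$$
Now apply (11) to $k_j=\sum_{j(\alpha)=j}\zeta_\alpha h_\alpha$ and take expectations. By Step 3,
$$\theta\operatorname{Re}\sum_{j(\alpha)\ne j(\beta)} Z_{\alpha\beta}\Lambda''(h_\alpha,h_\beta)\le\sum_\alpha\Big[\tfrac12\sigma_\alpha^-H_{f_{j(\alpha)}}(h_\alpha)+\tfrac12\sigma_\alpha^+H_{f_{j(\alpha)}}(ih_\alpha)\Big].$$
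Adding (10) with $w=\mu$ gives
$$\theta\mathcal E\le\mathcal R\le\mathcal E.$$
Since $\theta>1$, this forces $\mathcal R=0$. So all $\mu_\alpha$ and $h_\alpha$ vanish, and $D_\alpha f_{j(\alpha)}=0$.

Write $g_j=ce^{-x^TAx/2}$. The $n_j$ independent operators $D_\alpha$ of slot $j$ annihilate $g_j$, so they span the components of $\nabla+Ax$. Therefore $f_j/g_j$ is constant. ∎

**Proof of (b).** The function $u$ is a limit in $\mathcal S$ of finite sums of tensor products. Hence $\Lambda$ is weakly sequentially continuous on bounded sets. The spaces $X_j$ are reflexive, so $N(u)$ is attained.

The supremum $G(u)$ is also attained. Indeed, take a weak limit of a normalized maximizing sequence of Gaussian tuples. Its components are nonzero, and the Bargmann transforms converge pointwise. By (F1), each component is a Gaussian distribution. It lies in $L^{p_j}$ or in $S^{p_j}\subset L^2$, so it is a Gaussian function.

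Let $g$ be a normalized tuple attaining $G(u)$. Freezing all arguments but the $j$th gives a functional represented by a Gaussian function. This functional attains its norm on $X_j$ at a Gaussian, because $J^{-1}$ preserves Gaussians. By maximality, it attains its norm at $g_j$. Thus $g$ is stationary, and Proposition 7 proves (b).

**Proof of (a).** Choose $\varepsilon_k\downarrow0$. If $p_j>1$, put $p_j^{(k)}=p_j$. If $p_j=1$, choose $p_j^{(k)}\in(1,2]$ tending to $1$ so fast that $T_{\varepsilon_k}$ has norm at most $1+1/k$ from exponent $p_j^{(k)}$ to exponent $1$. This is possible by interpolation: $T_\varepsilon$ is a contraction at exponent $1$, and is bounded from exponent $2$ to exponent $1$.

Let $N_k$ be the norm of the Gaussian function $T_{\varepsilon_k}u$ for the exponents $p^{(k)}_j$. Let $g^{(k)}$ be its normalized Gaussian maximizer. Testing on fixed Schwartz functions gives $N(u)\le\liminf N_k$. On the other hand,
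$$N_k=\big|\Lambda\big(T_{\varepsilon_k}g_1^{(k)},\dots,T_{\varepsilon_k}g_m^{(k)}\big)\big|\le(1+1/k)^m\,G(u).$$
So $N(u)=G(u)=\lim N_k$. Moreover, the tuples $T_{\varepsilon_k}g^{(k)}$ form a maximizing sequence for $N(u)$.

**Proof of (c).** Since $J(g\otimes g')=Jg\otimes Jg'$, a tensor product of stationary Gaussian tuples is stationary. So Proposition 7 gives (c) under the hypotheses of (b). For the general case, use the approximation above with common choices of $\varepsilon_k$ and $p^{(k)}$ for $u$, $u'$ and $u\otimes u'$. ∎

**Remark 8 (symmetry).** Let $\Theta_j$ be linear or antilinear maps of the slots that are isometric for every exponent and commute with $T_\varepsilon$. Suppose that together they preserve $|\Lambda|$. By uniqueness, $\Theta_jg^{(k)}_j$ is a multiple of $g^{(k)}_j$. So in computing $N(u)$ we may restrict to Gaussians that are invariant, up to scalars, under all such symmetries.

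## 5. Proof of Theorem 2

For $k\in K$, $s\in[0,\infty)^n$ and $t\ge0$, put
$$P_t=\{a:s_a>t\},\qquad I_t=k\big(\mathbb R^{P_t}\times\{0\}\big).$$
Each $I_t$ is isotropic.

**Lemma 9.** *Fix a Gaussian distribution $u$ and $k\in K$. Uniformly in $s$,*
$$\log|\langle u,\hat kg_s\rangle|=\int_0^\infty\Big(\dim(\Gamma\cap I_t)-\tfrac12\dim I_t\Big)dt+O(1).$$
*The right side, still formed with $k$, is also an upper bound for $\log|\langle u,\hat k'g_s\rangle|$, uniformly for $k'$ in a neighbourhood of $k$.*

*Proof.* Let $(c,U)$ be the Bargmann data of the distribution $u_k=\langle u,\hat k\,\cdot\rangle$. Then $|c|$ is independent of $k$, and $U$ depends continuously on $k$. Regard $s$ as a diagonal matrix, and put $A=(1-U)/2$ and $B=(1+U)/2$. By (F1) and (F2),
$$|\langle u,\hat kg_s\rangle|=|c|\,|\det Y|^{-1/2},\qquad Y=e^sA+e^{-s}B.$$
We have $4\operatorname{Re}(Av,Bv)=|v|^2-|Uv|^2\ge0$, as well as $A+B=1$ and $s\ge0$. Hence, with absolute constants,
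$$|Yv|^2\asymp|e^sAv|^2+|e^{-s}Bv|^2\asymp|e^sAv|^2+|e^{-s}v|^2.$$
Write $s(P)=\sum_{a\in P}s_a$ and $|s|=\sum_as_a$. The Cauchy–Binet formula gives
$$|\det Y|^2\asymp\sum_{|P|=|P'|}|\det A_{PP'}|^2\,e^{2s(P)+2s(P')-2|s|}.\tag{12}$$

Let $\operatorname{rk}(P)$ be the rank of the columns of $A$ indexed by $P$, and put $\ell=\int_0^\infty\operatorname{rk}(P_t)\,dt$. Suppose $\det A_{PP'}\ne0$. Since $A$ is symmetric, both $P$ and $P'$ index independent columns. Thus
$$s(P)=\int_0^\infty|P\cap P_t|\,dt\le\ell,$$
and likewise $s(P')\le\ell$.

Choosing columns greedily in order of decreasing $s_a$ gives a column basis $P$ with $s(P)=\ell$. The set $P$ also indexes a row basis, so $\det A_{PP}\ne0$. Hence $|\det Y|^2\asymp e^{4\ell-2|s|}$. The lower bound persists for $k'$ near $k$, because the finitely many nonzero minors stay away from zero.

It remains to compute $\operatorname{rk}(P_t)$. If $Uv=v$, then $U^*v=v$ because $U$ is a contraction, and so $U\bar v=\bar v$. Thus $\ker A$ is invariant under conjugation. The Bargmann transform turns $\sqrt2\,\nabla$ into $\nabla_z-z$. So a real vector $v$ lies in $\ker A$ exactly when $v\cdot\nabla u_k=0$, that is, when $k(v,0)\in\Gamma$. Therefore
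$$\operatorname{rk}(P_t)=\dim I_t-\dim(\Gamma\cap I_t).$$
Since $|s|=\int_0^\infty\dim I_t\,dt$, the lemma follows. ∎

Next we claim that, in either type of slot, $g=\hat kg_s$ satisfies
$$\log\|g\|_p=\Big(\frac1p-\frac12\Big)\int_0^\infty\big(\dim I_t-\nu(I_t)\big)dt+O(1),\tag{13}$$
and that the right side is a *lower* bound for $\log\|\hat k'g_s\|_p$, uniformly for $k'$ near $k$.

In a Lebesgue slot, $\|g\|_p=C\,|g(0)|^{1-2/p}$ with $C=C(n,p)$. Apply Lemma 9 to $\delta_0$, whose symmetry space is $L$. Since $p\le2$, the claim follows.

In a Schatten slot, (F3) and $\|g\|_2=1$ give
$$\|g\|_p\asymp\prod_k(1-\lambda_k)^{1/2-1/p}\asymp\big(\|g\|_4^4\big)^{1/2-1/p}.$$
Moreover,
$$\|g\|_4^4=\int g(x,y)\,\bar g(x',y)\,g(x',y')\,\bar g(x,y')\,dx\,dy\,dx'\,dy'.$$
This is a Gaussian distribution evaluated at $g\otimes\bar g\otimes g\otimes\bar g$. Write $\overline{(x,\xi)}=(x,-\xi)$. The symmetry space of this distribution consists of the vectors
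$$\big(z_1+w_1,\ \overline{z_2+w_1},\ z_2+w_2,\ \overline{z_1+w_2}\big),\qquad z_i\in V',\ w_i\in V''.$$
Such a vector lies in $I\oplus\bar I\oplus I\oplus\bar I$ exactly when
$$z_1+w_1\in I,\qquad z_1-z_2\in I\cap V',\qquad w_1-w_2\in I\cap V''.$$
The intersection thus has dimension $\dim I+\nu(I)$. Lemma 9 gives
$$\log\|g\|_4^4=\int_0^\infty\big(\nu(I_t)-\dim I_t\big)\,dt+O(1),$$
with a locally uniform upper bound. This proves the claim.

Let $\Psi(I_1,\dots,I_m)$ be the left side of (1) minus the right side. For $g_j=\hat k_jg_{s_j}$, Lemma 9 and (13) give
$$\log\frac{|\Lambda(g)|}{\prod_j\|g_j\|_{p_j}}=\int_0^\infty\Psi(I_{1,t},\dots,I_{m,t})\,dt+O(1).$$
The upper bound holds uniformly on a neighbourhood of $(k_1,\dots,k_m)$.

If (1) holds, the integral is nonpositive. Finitely many such neighbourhoods cover the compact set of all $(k_1,\dots,k_m)$. So $G(u)<\infty$, and $N(u)<\infty$ by Theorem 1.

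Conversely, suppose $\Psi(I_1,\dots,I_m)>0$. Choose $k_j$ mapping a horizontal coordinate subspace onto $I_j$. Set $s_a=T$ on those coordinates and $s_a=0$ on the others. The ratio tends to infinity as $T\to\infty$. ∎

## 6. Proof of Theorem 3

Put $\eta=1-1/p_1-1/p_2>0$, and identify $\mathbb R^2$ with $\mathbb C$. For $R\ge1$ let
$$\Pi(z,w)=e^{-\frac\pi2|z|^2-\frac\pi2|w|^2+\pi z\bar w},\qquad \chi_R(z)=e^{-|z|^2/R^2},\qquad u_R=\chi_R(z)\Pi(z,w)\chi_R(w).$$
Since $|\Pi(z,w)|=e^{-\pi|z-w|^2/2}$, the kernel $u_R$ is a Gaussian function, and the operator $\Pi$ is bounded on every $L^p$.

*Lower bound for $N$.* Fix a nonzero smooth function $\phi\ge0$ supported in $|z|\le1/2$, and a large constant $M$. Let
$$f_1(z)=\sum_{\gamma\in M\mathbb Z^2,\ |\gamma|\le R}\phi(z-\gamma)e^{-i\pi\operatorname{Im}(z\bar\gamma)},\qquad f_2=\bar f_1.$$
In a diagonal term of $\Lambda(f_1,f_2)$, the phase is $\pi\operatorname{Im}\big((z-\gamma)\overline{(w-\gamma)}\big)$, which has modulus at most $\pi/4$. So each diagonal term has real part at least some $c>0$ independent of $M$ and $R$.

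For $M$ large and fixed, the off-diagonal terms with a given first index have total modulus at most $c/2$. Hence $|\Lambda(f_1,f_2)|\gtrsim R^2$, while $\|f_j\|_{p_j}\asymp R^{2/p_j}$. Thus $N(u_R)\gtrsim R^{2\eta}$.

*Upper bound for $G$.* Let $g$ be a Gaussian function. Then $h=\Pi(\chi_Rg)$ is a Gaussian of the form $Ce^{-\pi|z|^2/2+az^2}$. In rotated coordinates,
$$|h|=|C|e^{-\alpha x^2-\beta y^2},\qquad \alpha+\beta=\pi,\quad 0<\alpha\le\beta.$$
Since $\beta\in[\pi/2,\pi]$, Hölder's inequality in $x$ alone gives
$$\|\chi_Rh\|_{p_1'}\lesssim R^\eta\|h\|_{p_2}\lesssim R^\eta\|g\|_{p_2}.$$
So $G(u_R)\lesssim R^\eta$, and $N(u_R)/G(u_R)\to\infty$. ∎

## 7. Applications

### The Weyl calculus

Equip $\mathbb R^{2d}$ with the measure $d\mu=dz/(2\pi)^d$, and let $\rho(f)=\int f(z)\rho(z)\,d\mu(z)$. Twisted convolution is defined by $\rho(f\natural g)=\rho(f)\rho(g)$. Put
$$\varphi_p(\lambda)=(p/2)^{1/p}(1+\lambda)^{1/p}(1-\lambda)^{1/p'}.$$

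**Corollary 10.** (a) *For $1\le p\le2\le q\le\infty$,*
$$\|\rho\|_{L^p(\mu)\to S^q}=\sup_{0\le\lambda<1}\Big(\frac{\varphi_p(\lambda)}{(1-\lambda^q)^{1/q}}\Big)^d,$$
*where the denominator is $1$ for $q=\infty$. This is finite exactly when $q\ge p'$.*

(b) *For $m\ge2$ and $1\le p_j\le2$, the best constant in $|(f_1\natural\cdots\natural f_m)(0)|\le C\prod_j\|f_j\|_{L^{p_j}(\mu)}$ is*
$$C=\sup_{0\le\lambda_j<1}\Big(\frac{\prod_j\varphi_{p_j}(\lambda_j)}{1-\prod_j\lambda_j}\Big)^d .$$
*This is finite exactly when $\sum_j1/p_j'\ge1$.*

The endpoints of (a) are the theorem of Qiu and Xiong ($q=p'$) and Lieb's ambiguity inequality ($q=\infty$). For $m=3$, part (b) is the sharp Young inequality for $\natural:L^{p_1}\times L^{p_2}\to L^{p_3'}$.

*Proof.* The forms $\operatorname{tr}(\rho(f)B)$ and
$$\operatorname{tr}\big(\rho(f_1)\cdots\rho(f_m)\big)=(f_1\natural\cdots\natural f_m)(0)$$
are given by Gaussian distributions. Their moduli are invariant under $f\mapsto f\circ k^{-1}$, $B\mapsto\hat kB\hat k^{-1}$, for $k\in\mathrm U(d)$. They are also invariant under $f\mapsto\overline{f(x,-\xi)}$, $B\mapsto\bar B$.

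By Remark 8, it suffices to consider real radial Gaussians. These are the multiples of
$$f_\lambda(z)=\exp\Big(-\frac{1+\lambda}{4(1-\lambda)}|z|^2\Big),\qquad-1<\lambda<1.$$
Mehler's formula gives $\rho(f_\lambda)=(1-\lambda)^d\lambda^{\sum a_k^*a_k}$. Hence
$$\rho(f_\lambda)/\|f_\lambda\|_{L^p(\mu)}=\varphi_p(\lambda)^d\,\lambda^{\sum a_k^*a_k}.$$
Summing geometric series gives both formulas; replacing each $\lambda$ by $|\lambda|$ does not decrease the ratios. The finiteness statements follow from $1-\lambda^q\asymp1-\lambda$ for $q<\infty$, and from $1-\prod\lambda_j\asymp\max_j(1-\lambda_j)$. ∎

### Metaplectic quantizations

Let $\hat{\mathcal A}$ be any metaplectic operator on $L^2(\mathbb R^{2d})$. As in [Gi], put $W_{\mathcal A}(f,g)=\hat{\mathcal A}(f\otimes\bar g)$, and let $\mathrm{Op}_{\mathcal A}(a)$ be the operator with kernel $\hat{\mathcal A}^{-1}a$.

For $p_1,p_2\le2\le q$, Theorem 2 decides the boundedness of $W_{\mathcal A}:L^{p_1}\times L^{p_2}\to L^q$, and Theorem 1 gives its norm. The same holds for the map $(a,f)\mapsto\mathrm{Op}_{\mathcal A}(a)f$. No shift-invertibility is assumed.

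For Schatten bounds, the criterion shows that shift-invertibility is exactly what is needed. In our notation, $\mathcal A$ is shift-invertible when $\mathcal AV'\cap L=0$.

**Corollary 11.** *Let $1\le p<2\le q\le\infty$. Then $\mathrm{Op}_{\mathcal A}:L^p\to S^q$ is bounded if and only if $\mathcal A$ is shift-invertible and $q\ge p'$.*

*Proof.* The form $\langle\hat{\mathcal A}^{-1}a,B\rangle$ has $\Gamma=\{(\mathcal Az,\bar z)\}$. Each summand on the right of (1) is nondecreasing in $I_j$. So it suffices to test the pairs $(\mathcal AI,\bar I)$ with $I$ isotropic.

Put $M=\mathcal A^{-1}L$, $\alpha=\frac1p-\frac12>0$ and $\beta=\frac12-\frac1q$. Condition (1) becomes
$$\alpha\big(2\dim(I\cap M)-\dim I\big)\le\beta\big(\dim I-\nu(I)\big),$$
where $\nu$ refers to the Schatten slot. Since $M$ is Lagrangian, $\dim(M\cap V')=\dim(M\cap V'')$. If this dimension is positive, a line in $M\cap V'$ violates the condition.

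If it is zero, the choice $I=M$ forces $\alpha\le\beta$, that is, $q\ge p'$. Conversely, in this case
$$\dim(I\cap M)+\dim(I\cap V')\le\dim I,$$
and likewise for $V''$. Adding these gives $2\dim(I\cap M)-\dim I\le\dim I-\nu(I)$. The right side is nonnegative, so $\alpha\le\beta$ suffices. ∎

### Gaussian channels

**Corollary 12.** *Let $\Phi$ be any multimode bosonic Gaussian channel, and let $1\le p\le2\le q\le\infty$. Then $\|\Phi\|_{S^p\to S^q}$ equals the supremum over Gaussian input states. It is multiplicative under tensor products of Gaussian channels.*

*Proof.* After removing a displacement, $\Phi^*(\rho(z))=e^{-z^TYz/2}\rho(Xz)$ with $X$ real and $Y\ge0$. Thus
$$\operatorname{tr}(B\,\Phi(A))=\int\operatorname{tr}(B\rho(-z))\operatorname{tr}(A\rho(Xz))\,e^{-z^TYz/2}\,d\mu(z).$$
The map from the kernel of $A$ to $z\mapsto\operatorname{tr}(A\rho(z))$ is a multiple of a metaplectic operator. So this form is given by a Gaussian distribution. Theorem 1 yields multiplicativity and reduces the supremum to Gaussian kernels $A$.

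Complete positivity gives $\|\Phi(A)\|_q^2\le\|\Phi(|A|)\|_q\,\|\Phi(|A^*|)\|_q$, as in [Wa]. By (F3), $|A|$ and $|A^*|$ are multiples of Gaussian states. ∎

## References

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, The Brascamp–Lieb inequalities: finiteness, structure and extremals, *Geom. Funct. Anal.* 17 (2008).

[Be] W. Beckner, Inequalities in Fourier analysis, *Ann. of Math.* 102 (1975).

[Bh] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[BL] H. J. Brascamp, E. H. Lieb, Best constants in Young's inequality, its converse, and its generalization to more than three functions, *Adv. Math.* 20 (1976).

[BR] A. Botero, B. Reznik, Modewise entanglement of Gaussian states, *Phys. Rev. A* 67 (2003), 052311.

[DTG] G. De Palma, D. Trevisan, V. Giovannetti, The one-mode quantum-limited Gaussian attenuator and amplifier have Gaussian maximizers, *Ann. Henri Poincaré* 19 (2018).

[Ep] J. B. Epperson, The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel, *J. Funct. Anal.* 87 (1989).

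[FL] R. L. Frank, E. H. Lieb, Norms of quantum Gaussian multi-mode channels, *J. Math. Phys.* 58 (2017).

[Fo] G. B. Folland, *Harmonic Analysis in Phase Space*, Princeton University Press, 1989.

[GHG] V. Giovannetti, A. S. Holevo, R. García-Patrón, A solution of Gaussian optimizer conjecture for quantum channels, *Comm. Math. Phys.* 334 (2015).

[Gi] G. Giacchi, Boundedness of metaplectic operators within $L^p$ spaces, applications to pseudodifferential calculus, and time-frequency representations, arXiv preprint, May 2024.

[Hö] L. Hörmander, Symplectic classification of quadratic forms, and general Mehler formulas, *Math. Z.* 219 (1995).

[Ja] S. Janson, On complex hypercontractivity, *J. Funct. Anal.* 151 (1997).

[KR] A. Klein, B. Russo, Sharp inequalities for Weyl operators and Heisenberg groups, *Math. Ann.* 235 (1978).

[L1] E. H. Lieb, Gaussian kernels have only Gaussian maximizers, *Invent. Math.* 102 (1990).

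[L2] E. H. Lieb, Integral bounds for radar ambiguity functions and Wigner distributions, *J. Math. Phys.* 31 (1990).

[P1] *Gaussian Is All You Need: Rényi Optimizers and Optical Channel Simulation*, arXiv:2611.33955.

[P2] *From Qubit Tensorization to Gaussian Optimizers in Bosonic Systems*, arXiv:2610.28902.

[P3] *Quantum sharp Young inequality*, arXiv:2612.16469.

[P4] *Extremal time-frequency representations for Lieb's uncertainty principle*, arXiv:2612.16844.

[QX] H. Qiu, X. Xiong, Noncommutative sharp Hausdorff–Young inequalities, arXiv:2609.10424.

[Wa] J. Watrous, Notes on super-operator norms induced by Schatten norms, *Quantum Inf. Comput.* 5 (2005).

[WH] R. F. Werner, A. S. Holevo, Counterexample to an additivity conjecture for output purity of quantum channels, *J. Math. Phys.* 43 (2002).
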